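\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cok}{Coker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\def\lam{\lambda}
\def\eps{\epsilon}
\def\endproof{\hfill{$\square$} \medskip}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\H{\mathcal{H}}
\def\sli{\mathcal{P}}
\def\B{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\N{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\Stab{\mathrm{Stab}}
\def\Db{\mathrm{D}^b}
\def\id{\mathrm{id}}
\def\Hb{\Hom^{\bullet}}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

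\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Stability conditions with full support]
{Mass growth and moduli for stability conditions with full support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ikeda asked whether mass growth equals categorical entropy in the absence of
algebraic stability conditions. Halpern-Leistner and Robotis conjectured a
mass-Hom bound which would imply this equality, as well as the existence of
proper moduli spaces. We show that the equality and the bound both fail on a
smooth projective variety with a full exceptional collection, for stability
conditions which have the support property with respect to the whole
Grothendieck group. They fail on an entire connected component of the stability
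manifold, and so does the boundedness of stable objects of a fixed class. We also
show that moduli of semistable objects can be non-projective even on a bounded
family. The main tool is an operation which identifies two stable objects and
preserves the support property.
\end{abstract}

\maketitle

\section{Introduction}
Dimitrov-Haiden-Katzarkov-Kontsevich \cite{DHKK} attached two growth rates to an
endofunctor $F$ of a triangulated category. The entropy $h_t(F)$ depends only on
the category. The mass growth $h_{\sigma,t}(F)$ depends on a stability condition
$\sigma$ and is the analogue of volume growth. Ikeda \cite{Ik} proved that
$h_{\sigma,t}(F)\le h_t(F)$, with equality if $\sigma$ can be deformed to an
algebraic stability condition. He left open whether equality always holds, with
derived categories of varieties particularly in mind.

This question has turned out to be tied to the moduli theory of stable objects.
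A stability condition has a {\it mass-Hom bound} \cite{HLR} if for every object
$G$ there is a constant $C_G$ with
\[
\dim\Hom(G,E)\le C_G\, m_\sigma(E)\qquad\text{for all }E,
\]
where $m_\sigma$ is the mass. Halpern-Leistner and Robotis showed that this bound
yields proper good moduli spaces, and conjectured that it holds for every
stability condition on a smooth and proper category. On a smooth projective
variety it also yields $h_{\sigma,t}(F)=h_t(F)$ \cite{Yo}. The bound is known on
the component containing the stability conditions constructed by Li
\cite{Li,LLL}, and it implies the support property with respect to the full
numerical Grothendieck group \cite{Che}.

Conversely, the full support property gives $|\chi(G,E)|\le C_G\,m_\sigma(E)$,
which is the numerical part of the mass-Hom bound. It is also the standing
assumption of \cite{Ik}. In this paper we show that it implies neither the
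equality of the two growth rates, nor boundedness, nor projectivity.

\subsection{A gap between mass growth and entropy}
By a {\it tower} we mean a complex variety obtained from a point by repeatedly
taking projective bundles. A tower $X$ is smooth, projective and rational, and it
has a full exceptional collection of line bundles. So its Grothendieck group
$K(X)$ is free of finite rank and equals the numerical Grothendieck group. We
write $\Stab(X)$ for the manifold of stability conditions on $\Db(X)$ with the
support property with respect to $K(X)$.

\begin{thm}[Theorem \ref{thm:gap}]
\label{thm:intro1}
There are a tower $X$, a connected component $\Sigma\subset\Stab(X)$ and a
Fourier-Mukai endofunctor $F$ of $\Db(X)$ such that
\[
-\infty<h_{\tau,t}(F)=h_t(F)-2\log(2+\sqrt3)
\]
for all $\tau\in\Sigma$ and all $t\in\R$.
\end{thm}

A tower has a tilting bundle \cite{CM}, so this is also an example in the derived
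category of a finite dimensional algebra. In particular $\Stab(X)$ has another
component, on which the two growth rates agree. Varieties with disconnected
stability manifolds were found by Nordskova \cite{No} and Ouchi-Yoshida
\cite{OY}. Theorem \ref{thm:intro1} shows that mass growth can tell components
apart.

\subsection{Boundedness and projectivity}
Recall that two semistable objects are S-equivalent if they have the same stable
factors.

\begin{thm}[Theorem \ref{thm:unbounded} and Theorem \ref{thm:nonproj}]
\label{thm:intro2}
One can choose $X$ and $\Sigma$ in Theorem \ref{thm:intro1} so that the following
also hold.
\begin{itemize}
\item[(1)] For every $\tau\in\Sigma$ there are an object $G$ and $\tau$-stable
objects $E_1,E_2,\dots$, all of the same class in $K(X)$ and of the same phase,
such that $\dim\Hom(G,E_n)\to\infty$.
\item[(2)] For some $\sigma\in\Sigma$ there is a family of $\sigma$-semistable
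objects of fixed class and phase, over a smooth projective scheme $M$, such that
no morphism from $M$ to a projective space has the S-equivalence classes as its
nonempty fibers.
\end{itemize}
\end{thm}

By (1), no point of $\Sigma$ has a mass-Hom bound, and each has a class whose
stable objects are not parametrized by a stack of finite type. Thus the conjecture
of Halpern-Leistner and Robotis and \cite[Conjecture 1.1 (ii)]{PT} are false even
under the full support property.

Part (2) concerns the projectivity of Bridgeland moduli spaces, for which see
\cite{BM2,AHL}. The scheme $M$ is not connected, but it is of finite type, so this
obstruction is different from unboundedness. It shows that the semistable objects
in question have no coarse moduli space which is a disjoint union of
quasi-projective schemes.

\subsection{Realization with full support}
Both theorems come from a general construction. We call a stability condition
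{\it rational} if its central charge has finitely generated image contained in
$\Q(i)$. Such a stability condition has the support property with respect to this
image for trivial reasons, but it need not have it for any larger lattice.

\begin{thm}[Theorem \ref{thm:realization}]
\label{thm:intro3}
Let $\sigma_0=(Z_0,\sli_0)$ be a rational stability condition on a proper dg
category $\D_0$ which has a full exceptional collection of $\sigma_0$-stable
objects. Then there are a tower $X$, a stability condition $\sigma\in\Stab(X)$
and a faithful exact functor $\iota\colon\D_0\to\Db(X)$ which preserves stable
objects, phases and central charges, and which kills $\Ker Z_0$ in the
Grothendieck group.
\end{thm}

We apply this to two rational stability conditions which fail the full support
property. One lies on the boundary of the known stability conditions on an
abelian threefold. The other comes from Nagata's strictly nef divisor on a
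rational surface. In both, some objects have a large class and a small mass. The
functor $\iota$ makes their classes small, but it keeps their masses and does not
decrease their Hom spaces.

\subsection{Comparison with classical constructions}
The proof of Theorem \ref{thm:intro3} imitates the passage from a smooth curve to
a nodal one. Two stable objects take the place of the two points, and identifying
them imposes a relation in the Grothendieck group. Unlike a nodal curve, the
resulting category is smooth and proper if the two objects are orthogonal and one
of them is exceptional. Forcing numerical relations by gluing is also the idea of
Hironaka's non-projective threefold \cite{Hi}.

The auxiliary category in Section \ref{sec:identified} is modelled on the
Auslander order of a node \cite{BD,KL}. Orthogonal complements of exceptional
objects in gluings of curves appear in \cite{AK}. The sequences
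\eqref{eq:sandwich} imitate the description of sheaves on a nodal curve by
generalized parabolic bundles \cite{Bh}. The passage from categories to varieties
is essentially due to Orlov \cite{Or2}.

Our variety $X$ has large dimension, and $F$ is not an autoequivalence. We do not
know whether Theorem \ref{thm:intro1} can occur for an autoequivalence, or whether
any of these phenomena can occur with full support on a Calabi-Yau variety.

\subsection*{Notations}
The base field is $\C$. A category means a proper pretriangulated dg category,
which we do not distinguish from its homotopy category. A functor means a
quasi-functor. Functors between derived categories of smooth projective varieties
are therefore of Fourier-Mukai type \cite{To}. We put $\Hom^k(D,E)=\Hom(D,E[k])$
and write $\Hb(D,E)$ for the resulting graded vector space. In a semiorthogonal
decomposition $\langle\D_1,\D_2\rangle$ we have $\Hb(\D_2,\D_1)=0$. For classes of
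objects $\mathcal{X},\mathcal{Y}$, we write $\mathcal{X}*\mathcal{Y}$ for the
class of objects $E$ in exact triangles $A\to E\to B$ with $A\in\mathcal{X}$ and
$B\in\mathcal{Y}$. This operation is associative. The symbol $\asymp$ means that
the ratio of the two sides stays between two positive constants.

\section{Preliminaries}
We recall the facts we need on stability conditions and growth rates, and then
explain how to pass from categories to varieties.

\subsection{Rational stability conditions}
A stability condition $\sigma=(Z,\sli)$ on $\D$ is understood in the sense of
\cite{Br1}. It has the {\it support property} \cite{KS} with respect to a
homomorphism $v\colon K(\D)\to\Lambda$ to a free abelian group of finite rank if
$Z$ factors through $v$ and $\lVert v(E)\rVert\le C|Z(E)|$ for a constant $C$ and
all semistable $E$. We always assume this for some $v$. Then each $\sli(\phi)$ has
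finite length, so every object has finitely many stable factors. Moreover $\sigma$
deforms along any small deformation of $Z$ in $\Hom(\Lambda,\C)$, and a given
stable object stays stable under small deformations (see \cite{Br1},
\cite[Appendix A]{BMS} and \cite[Proposition 3.3]{BM1}). We say that $\sigma$ has
{\it full support} if $K(\D)$ is free of finite rank and we can take $v=\id$.

Multiplying $Z$ by an element of $\Q(i)^\times$ and shifting the phases
accordingly preserves rationality. We call this a {\it rational rotation}.

\begin{lem}[\cite{AP}, Proposition 5.0.1 and \cite{Br1}, Proposition 2.4]
\label{lem:rational}
The heart $\sli((0,1])$ of a rational stability condition is noetherian.
Conversely, let $\H$ be a noetherian heart of a bounded t-structure, and let
$Z\colon K(\H)\to\Q(i)$ have finitely generated image. If $Z$ maps all nonzero
objects of $\H$ into $\{\Im z>0\}\cup\R_{<0}$, then $(Z,\H)$ is a rational
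stability condition.
\end{lem}

We write $r:=\Im Z$. An object $E$ of the heart is called {\it torsion} if
$r(E)=0$, and {\it torsion-free} if it has no nonzero torsion subobject.

\begin{defi}
A functor between categories with stability conditions {\it preserves stability}
if it preserves central charges and sends stable objects to stable objects of the
same phase.
\end{defi}

Such a functor preserves semistable objects and Harder-Narasimhan filtrations.

\subsection{Entropy and mass growth}
The {\it complexity} $\delta_t(D,E)$ is the infimum of $\sum_j e^{n_jt}$ over all
ways of writing $E\oplus E'\in D[n_1]*\dots*D[n_k]$. If $E$ has Harder-Narasimhan
factors $A_j$ of phases $\phi_j$, its {\it mass} is
$m_{\sigma,t}(E)=\sum_j|Z(A_j)|e^{\phi_jt}$, and $m_\sigma:=m_{\sigma,0}$. For an
endofunctor $F$ and a split-generator $G$, one sets
\[
h_t(F)=\lim_{n\to\infty}\frac1n\log\delta_t(G,F^nG),\qquad
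h_{\sigma,t}(F)=\sup_E\limsup_{n\to\infty}\frac1n\log m_{\sigma,t}(F^nE).
\]
We also put $p_t(D,E):=\sum_k\dim\Hom^k(D,E)\,e^{-kt}$.

\begin{prop}[\cite{DHKK}, Section 2]
\label{prop:DHKK}
We have $\delta_t(E_1,E_3)\le\delta_t(E_1,E_2)\delta_t(E_2,E_3)$. The complexity
is subadditive on direct sums in the second variable, and functors do not increase
it. If $G$ is a split-generator of a smooth and proper category, then for each $t$
we have $\delta_t(G,E)\asymp p_t(G,E)$ uniformly in $E\ne0$.
\end{prop}

\begin{prop}[\cite{Ik}, Propositions 3.4, 3.9, 3.10 and Theorem 3.5]
\label{prop:Ikeda}
Let $\sigma$ have full support and let $G$ be a split-generator.
\begin{itemize}
\item[(1)] $m_{\sigma,t}(E)\le m_{\sigma,t}(D)\,\delta_t(D,E)$ for $D\neq0$.
\item[(2)] The supremum defining $h_{\sigma,t}(F)$ is attained at $E=G$.
\item[(3)] If $\tau$ is in the connected component of $\sigma$, then
$m_{\tau}(E)\asymp m_{\sigma}(E)$ uniformly in $E\ne0$, and
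$h_{\tau,t}(F)=h_{\sigma,t}(F)$.
\end{itemize}
\end{prop}

\subsection{Complemented categories}
\label{sec:complemented}
\begin{defi}
A category $\D$ is {\it complemented} if there is a category with a full
exceptional collection which has a semiorthogonal decomposition
$\langle\D,E_1,\dots,E_k\rangle$ with $E_1,\dots,E_k$ exceptional.
\end{defi}

A complemented category is smooth and proper. For $M\in\D$, we adjoin to the dg
category $\D$ an object $U$ with
\[
\RHom(U,U)=\C,\qquad\RHom(U,E)=\RHom(M,E),\qquad\RHom(E,U)=0
\]
for $E\in\D$, and take the pretriangulated hull. We denote the result by
$\D\{M\}=\langle U,\D\rangle$. The identity of $M$ gives a morphism $U\to M$.
Performing the same construction on $\langle\D,E_1,\dots,E_k\rangle$, we see that
$\D\{M\}$ is complemented if $\D$ is.

\begin{prop}
\label{prop:embedding}
Let $\D$ be a complemented category with a rational stability condition which has
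full support. Then there are a tower $X$, a rational $\sigma\in\Stab(X)$ and a
fully faithful functor $\D\to\Db(X)$ which preserves stability and has a left
inverse.
\end{prop}
{\bf Proof. }
We first show that any category with a full exceptional collection
$E_1,\dots,E_n$ is equivalent to the subcategory generated by a part of a full
exceptional collection on a tower $X$, where the latter collection consists of
line bundles and contains $\cO_X$. This is a variant of
\cite[Theorem 5.8]{Or2}; compare also \cite{ES}.

Suppose that this is done for $\B=\langle E_1,\dots,E_{n-1}\rangle$. The category
$\langle\B,E_n\rangle$ is determined by the $\B$-module $\RHom(-,E_n)$
\cite[Section 4]{KL}, and this module is represented by an object
$M\in\B\subset\Db(X)$. After shifting $E_n$, we can write $M$ as a complex of
vector bundles $M^0\to\dots\to M^s$ with $s\ge1$. On $X\times\bP^1$, the
surjection $\cO(-1)^{\oplus2}\to\cO$ gives a map of complexes
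\[
M^s[-s]\boxtimes\cO(-1)^{\oplus2}\to M\boxtimes\cO .
\]
Its cone has direct image $M$ on $X$. The last differential of the cone is
surjective, so the cone is quasi-isomorphic to a complex of vector bundles in
degrees $0,\dots,s-1$. Repeating this, we get a vector bundle $\V$ on
$X\times(\bP^1)^s$ with derived direct image $M$. Adding copies of $\cO(-1)$ from
one factor, we may assume that $\V$ has rank at least two. Let $X'$ be the
projective bundle whose $\cO(1)$ has direct image $\V$, and let $q\colon X'\to X$
be the projection. Then $\RHom(q^*B,\cO(1))=\RHom(B,M)$ and
$\RHom(\cO(1),q^*B)=0$ for $B\in\B$. Hence
$\langle q^*\B,\cO(1)\rangle\simeq\langle\B,E_n\rangle$, and the projective bundle
formula gives the required collection on $X'$.

Mutating the remaining line bundles to the right, we obtain
$\Db(X)=\langle\D,E'_1,\dots,E'_l\rangle$ for a tower $X$ and exceptional objects
$E'_j$. The projection onto $\D$ is a left inverse of the inclusion. It remains to
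extend a stability condition $(Z,\sli)$ from $\D$ to $\langle\D,E\rangle$ for an
exceptional object $E$. This is a simple case of gluing \cite{CP}.

Let $M\in\D$ represent $\RHom(-,E)$ on $\D$, and shift $E$ so that all phases of
$M$ are less than $-1$. For $A\in\sli(\phi)$ and an integer $k\le\phi$ we have
\[
\Hom(A,E[k])=\Hom(A,E[k+1])=0.
\]
Put $Z(E):=1$. Enlarge $\sli(k)$ by direct sums with copies of $E[k]$ for
$k\in\Z$, and keep the other $\sli(\phi)$. The first vanishing gives the Hom axiom
of a slicing. Every object lies in $(V\otimes E)*\D$ for a graded vector space
$V$, and the second vanishing lets us reorder its factors by decreasing phase. So
we get a rational stability condition. Its stable objects are those of $\D$ and
the shifts of $E$, hence it has full support.
\endproof

\section{Identification of stable objects and full support}
\subsection{The identified category}
\label{sec:identified}
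Let $\D$ be a complemented category, and let $P,T\in\D$ satisfy
\begin{equation}
\label{eq:assumption}
\begin{gathered}
\Hb(P,P)=\C,\qquad \Hb(P,T)=\Hb(T,P)=0,\\
\Hb(T,T)=\C\oplus N\quad\text{with $N$ in positive degrees.}
\end{gathered}
\end{equation}
In $\D\{P\oplus T\}=\langle U,\D\rangle$, let $K_P$ and $K_T$ be the cones of the
two components $U\to P$ and $U\to T$ of the canonical morphism. For $E\in\D$, the
defining triangles give
\begin{equation}
\label{eq:table}
\begin{aligned}
\Hb(E,K_P)&=\Hb(E,P),&\quad\Hb(E,K_T)&=\Hb(E,T),\\
\Hb(K_P,E)&=\Hb(T,E)[-1],&\Hb(K_T,E)&=\Hb(P,E)[-1],\\
\Hb(U,K_P)&=0,&\Hb(U,K_T)&=N.
\end{aligned}
\end{equation}
From the first and third rows, $K_P$ and $K_T$ are exceptional,
$\Hb(K_T,K_P)=0$ and $\Hb(K_P,K_T)=N[-1]$. So we can define $\D'$ by
\[
\D\{P\oplus T\}=\langle\D',K_P,K_T\rangle .
\]
Let $\Pi$ be the left adjoint of the inclusion of $\D'$. Put
$\pi:=\Pi|_{\D}$ and $S:=\Pi U$. Since $\Pi$ kills $K_P$ and $K_T$, we can
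identify $\pi P=S=\pi T$. We write
\[
S\xrightarrow{\ \Delta\ }\pi(P\oplus T)\xrightarrow{\ \nabla\ }S
\]
for the diagonal and the difference map.

The functor $\Pi$ is the left mutation through $K_T$ followed by the left mutation
through $K_P$. So by \eqref{eq:table}, for $E\in\D$ the cone $C_E$ of the unit
$E\to\pi E$ satisfies
\begin{equation}
\label{eq:cone}
C_E\in\bigl(\Hb(P,E)\otimes K_T\bigr)*\bigl(W_E\otimes K_P\bigr),
\end{equation}
where the graded vector space $W_E$ lies in a triangle
\begin{equation}
\label{eq:W}
\Hb(T,E)\to W_E\to\Hb(P,E)\otimes N .
\end{equation}
For any $D\in\D\{P\oplus T\}$, the cone of $\Hb(D,E)\to\Hb(\Pi D,\pi E)$ is
$\Hb(D,C_E)$.

\begin{lem}
\label{lem:formal}
The category $\D'$ is complemented, and the following hold.
\begin{itemize}
\item[(1)] $K(\D')=K(\D)/\Z([P]-[T])$. Every $A\in\D'$ lies in a triangle
$\pi E\to A\to V\otimes S$ with $E\in\D$ and $V$ a finite dimensional graded
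vector space.
\item[(2)] If $D,E\in\D$ and $\Hb(D,P\oplus T)=0$, then
$\Hb(D,E)\cong\Hb(\pi D,\pi E)$.
\item[(3)] If $\kappa\colon\D\to\cC$ is a functor with $\kappa P\cong\kappa T$,
then $\kappa\cong\kappa'\pi$ for a functor $\kappa'\colon\D'\to\cC$.
\end{itemize}
\end{lem}
{\bf Proof. }
The first assertion and (1) follow from the two semiorthogonal decompositions of
$\D\{P\oplus T\}$. Part (2) follows from \eqref{eq:table} and \eqref{eq:cone}.

For (3), replace $\cC$ by a quasi-equivalent category so that $\kappa$ is a dg
functor. Choose a closed morphism $\theta\colon\kappa P\to\kappa T$ of degree zero
representing an isomorphism. Extend $\kappa$ to $\D\{P\oplus T\}$ by sending $U$
to $\kappa P$, and $f\in\RHom(U,E)=\RHom(P\oplus T,E)$ to
$\kappa(f)\circ(\id,\theta)$. The extension kills $K_P$ and $K_T$, so it inverts
the unit $E\to\pi E$. Let $\kappa'$ be its restriction to $\D'$.
\endproof

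\begin{lem}
\label{lem:low}
Let $\H\subset\D$ be the heart of a bounded t-structure with $P,T\in\H$, and let
$D,E\in\H$.
\begin{itemize}
\item[(1)] $\Hom^k(\pi D,\pi E)=0$ for $k<0$.
\item[(2)] If $\Hom(P\oplus T,E)=0$, then $\Hom(D,E)\cong\Hom(\pi D,\pi E)$, and
every morphism $S\to\pi E[1]$ has the form $\pi(e)\circ\Delta$ with
$e\colon P\oplus T\to E[1]$.
\item[(3)] Every morphism $\pi D\to S$ has the form $\nabla\circ\pi(f)$ with
$f\colon D\to P\oplus T$.
\end{itemize}
\end{lem}
{\bf Proof. }
By \eqref{eq:table}, \eqref{eq:cone} and \eqref{eq:W}, the space $\Hb(D,C_E)$ lies
in degrees $\ge0$. This gives (1). If $\Hom(P\oplus T,E)=0$, then it lies in
degrees $\ge1$, and $\Hb(U,C_E)=\Hb(P,E)\otimes N$ lies in degrees $\ge2$. Since
$\Hom^1(U,E)=\Hom^1(P\oplus T,E)$, this gives (2).

For (3), let $U'$ be the cone of $U\to P\oplus T$. Then $\Pi$ sends
$P\oplus T\to U'$ to $\nabla$. The triangles $T\to U'\to K_P$ and
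$P\to U'\to K_T$ give $\Hb(K_T,U')=0$ and $\Hb(K_P,U')=N[-1]$. Hence the cone of
$U'\to\Pi U'$ is $N\otimes K_P$. As $\Hb(D,N\otimes K_P)$ lies in degrees $\ge1$,
we get $\Hom(D,P\oplus T)=\Hom(D,U')\cong\Hom(\pi D,S)$.
\endproof

\subsection{The induced stability condition}
The following theorem is the core of the paper.

\begin{thm}
\label{thm:identify}
Let $\sigma=(Z,\sli)$ be a rational stability condition on $\D$ with the support
property with respect to $v\colon K(\D)\to\Lambda$. Let $P,T$ satisfy
\eqref{eq:assumption}. Assume that they are stable of the same phase and that
$v(P)=v(T)$. Then $\D'$ has a rational stability condition $\sigma'$ such that
$\pi$ preserves stability, and $\sigma'$ has the support property with respect to
the induced map $K(\D')\to\Lambda$.
\end{thm}

After a rational rotation we may assume that $P$ and $T$ have phase $1$. They are
then non-isomorphic simple objects of the noetherian heart $\H=\sli((0,1])$. Let
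$\H'\subset\D'$ be the extension closure of $\pi\H$. We keep the notation $v,Z,r$
for the induced maps on $K(\D')$.

\begin{lem}
\label{lem:heart}
$\H'$ is the heart of a bounded t-structure on $\D'$, and every nonzero morphism
$\pi D\to S$ with $D\in\H$ is an epimorphism in $\H'$.
\end{lem}
{\bf Proof. }
Call $B\in\H'$ {\it good} if $B*\H'[1]\subset\H'[1]*\H'$. The zero object is good,
and an extension of good objects is good. We use the following criterion.
\begin{itemize}
\item[$(\ast)$] Suppose that for every $D\in\H$, the cone of every nonzero
morphism $\pi D\to B$ lies in $\H'[1]*B'$ for some good $B'$. Then $B$ is good.
\end{itemize}
Indeed, an object of $B*\pi D[1]$ is the cone of a morphism $\pi D\to B$, and the
cone of the zero morphism lies in $\pi D[1]*B$. So
$B*\pi D_1[1]*\dots*\pi D_n[1]\subset\H'[1]*\H'$ by induction on $n$.

By Lemma \ref{lem:low} (3), a nonzero morphism $\pi D\to S$ is
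$\nabla\circ\pi(f)$, where the image $I$ of $f$ is $P$, $T$ or $P\oplus T$. The
cone of $\nabla\colon\pi I\to S$ is $0$ or $S[1]$, and the cone of
$\pi D\to\pi I$ is $\pi(\Ker f)[1]$. So the cone of $\pi D\to S$ lies in $\H'[1]$,
and $S$ is good by $(\ast)$.

Next we show that $\pi E$ is good for all $E\in\H$. By noetherian induction we may
assume this for all quotients of $E$ by nonzero subobjects. If $E$ contains $P$ or
$T$, then $\pi E$ is an extension of good objects. Otherwise, by Lemma
\ref{lem:low} (2), a nonzero morphism $\pi D\to\pi E$ is $\pi(f)$ with $f\neq0$.
Its cone lies in $\pi(\Ker f)[1]*\pi(\Cok f)$, and $(\ast)$ applies.

Thus $\H'*\H'[1]\subset\H'[1]*\H'$. By Lemma \ref{lem:low} (1), there are no
morphisms of negative degree between objects of $\H'$. Hence also
$\H'*\H'[k]\subset\H'[k]*\H'$ for $k\ge2$. By Lemma \ref{lem:formal} (1), every
object of $\D'$ lies in some $\H'[k_1]*\dots*\H'[k_n]$, and these inclusions let
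us sort the $k_j$ into non-increasing order. So $\H'$ is a heart by
\cite[Lemma 3.2]{Br1}. A morphism in $\H'$ with cone in $\H'[1]$ is an
epimorphism, which gives the second assertion.
\endproof

\begin{lem}
\label{lem:stability}
The pair $\sigma'=(Z,\H')$ is a rational stability condition, and $\pi$ preserves
stability.
\end{lem}
{\bf Proof. }
Every nonzero object of $\H'$ has a filtration with factors $\pi D$ for
$0\ne D\in\H$. So $Z$ has the required positivity on $\H'$. The exact functor
$\pi\colon\H\to\H'$ kills no nonzero object, since it preserves $Z$. If $E\in\H$ is
torsion-free, then so is $\pi E$ by Lemma \ref{lem:low} (2). Hence every
$A\in\H'$ has a filtration whose factors are torsion or torsion-free. It follows
that $|Z|$ is bounded on the torsion subobjects of $A$. Since $Z$ has discrete
image, ascending chains of torsion subobjects of $A$ stabilize. In an arbitrary
ascending chain $A_1\subset A_2\subset\dots\subset A$, the numbers $r(A_n)$ are
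constant from some index $m$ on, and then the $A_n/A_m\subset A/A_m$ are torsion.
So $\H'$ is noetherian, and Lemma \ref{lem:rational} applies.

Let $E\in\H$ be stable of phase $1$, that is, simple and torsion. A nonzero
subobject of $\pi E$ contains some $\pi D\neq0$. The inclusion $\pi D\to\pi E$ is
an epimorphism, by Lemma \ref{lem:heart} if $E$ is $P$ or $T$, and by Lemma
\ref{lem:low} (2) otherwise. So $\pi E$ is simple.

Let $E\in\H$ be stable of phase less than $1$, and let $0\ne A\subsetneq\pi E$.
Choose $E'\subset E$ maximal such that $r(A\cap\pi E')=r(E')$. By maximality,
$E/E'$ is torsion-free. Suppose that the image of $A$ in $\pi(E/E')$ is nonzero.
Then it contains some $\pi D\ne0$, and by Lemma \ref{lem:low} (2) this subobject
is $\pi(E''/E')$ with $E'\subsetneq E''\subset E$. But then
$r(A\cap\pi E'')=r(E')+r(D)=r(E'')$, a contradiction. So $A\subset\pi E'$, and the
quotient is torsion. The phases therefore satisfy
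\[
\phi(A)\le\phi(E')\le\phi(E).
\]
The first inequality is strict unless $A=\pi E'$, and the second is strict unless
$E'=E$. Hence $\pi E$ is stable.
\endproof

\subsection{The support property}
A $\sigma'$-semistable object lies between two objects of $\pi\H$, but we have no
bound for their masses. We bound their classes modulo $v(P)$ instead. For a linear
form $\ell\colon\Lambda\to\R$ we write $\ell(E):=\ell(v(E))$.

\begin{lem}
\label{lem:sandwich}
Let $\ell\colon\Lambda\to\R$ be linear with $\ell(P)=0$. There is a constant $C$
with the following property. Let $0<\phi<1$, and let $E_1\subset E_2$ in $\H$ be
such that $E_1\in\sli((0,\phi])$, $E_2\in\sli([\phi,1])$, and $E_2/E_1$ is a
direct sum of copies of $P$ and $T$. Then
\[
|\ell(E_2)|\le C\,\frac{r(E_2)}{\sin\pi\phi}.
\]
\end{lem}
{\bf Proof. }
For small $\eps>0$ there are stability conditions $\sigma_\pm$ with central charges
$Z\pm i\eps\ell$, whose slicings are at distance less than $1/4$ from $\sli$, and
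for which $P$ and $T$ are stable. The central charges of $P$ and $T$ do not change,
so their phases are still $1$. Fix such an $\eps$.

First let $\phi=1/2$. The $\sigma_\pm$-phases of $E_2$ are greater than $1/4$.
Those of $E_1$ are less than $3/4$, and $E_2/E_1$ has phase $1$. So those of $E_2$
are at most $1$. Thus $E_2$ lies in the hearts of both $\sigma_+$ and $\sigma_-$.
This gives $r(E_2)\pm\eps\ell(E_2)\ge0$, that is, $|\ell(E_2)|\le r(E_2)/\eps$.

If $\phi>1/2$, let $B\subset E_1$ be the part of the Harder-Narasimhan filtration
with phases greater than $1/2$, and put $E'_j:=E_j/B$. If $\phi<1/2$, let
$E'_2\subset E_2$ be the part with phases at least $1/2$, and put $B:=E_2/E'_2$ and
$E'_1:=E_1\cap E'_2$. In both cases $E'_1\subset E'_2$ satisfies the assumptions
for the phase $1/2$, and $[E_2]=[B]+[E'_2]$. The phases of $B$ lie between $\phi$
and $1/2$, so $m_\sigma(B)\le r(B)/\sin\pi\phi$. The support property of $\sigma$
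gives a constant $C'$ with $|\ell|\le C'm_\sigma$ on all objects. Hence
\[
|\ell(E_2)|\le C'\frac{r(B)}{\sin\pi\phi}+\frac{r(E'_2)}{\eps},
\]
and we can take $C=\max\{C',1/\eps\}$.
\endproof

{\bf Proof of Theorem \ref{thm:identify}. }
Only the support property remains. The space $\Hom(\Lambda,\R)$ is spanned by
$\Re Z$ and the forms $\ell$ with $\ell(P)=0$. So we fix such an $\ell$ and bound
$|\ell(A)|/|Z(A)|$ for $\sigma'$-semistable $A$ of phase $\phi\in(0,1]$. If
$\phi=1$, then $A$ is an iterated extension of objects of $\pi\sli(1)$, and the
bound for $\sigma$ applies.

Let $\phi<1$, so that $A$ is torsion-free. The triangle of Lemma \ref{lem:formal}
(1) gives an exact sequence
\[
V^{-1}\otimes S\to\pi H^0(E)\to A\to V^0\otimes S
\]
in $\H'$. The image of the middle map is $\pi E_1$, where $E_1$ is the quotient of
$H^0(E)$ by its maximal torsion subobject. As $S$ is simple, we have
$A/\pi E_1\cong S^{\oplus k}$ for some $k$. By Lemma \ref{lem:low} (2), the class
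of this extension is $\pi(e)\circ\Delta^{\oplus k}$ for some
$e\colon(P\oplus T)^{\oplus k}\to E_1[1]$. Let $E_2\in\H$ be the extension defined
by $e$. We obtain exact sequences
\begin{equation}
\label{eq:sandwich}
0\to\pi E_1\to A\to S^{\oplus k}\to0,\qquad
0\to A\to\pi E_2\to S^{\oplus k}\to0 .
\end{equation}
Since $\pi$ preserves Harder-Narasimhan filtrations, they show that
$E_1\in\sli((0,\phi])$ and $E_2\in\sli([\phi,1])$. They also give
$\ell(E_2)=\ell(A)$ and $r(E_2)=r(A)=|Z(A)|\sin\pi\phi$. So Lemma
\ref{lem:sandwich} yields $|\ell(A)|\le C|Z(A)|$.
\endproof

\subsection{Realization with full support}
We now identify the members of an exceptional collection with mutually orthogonal
objects whose classes span a lattice of rank at most two.

\begin{thm}
\label{thm:realization}
Let $\sigma_0=(Z_0,\sli_0)$ be a rational stability condition on a category $\D_0$
with a full exceptional collection $P_1,\dots,P_n$ of $\sigma_0$-stable objects.
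Then there are a tower $X$, a rational $\sigma\in\Stab(X)$, functors
$\iota\colon\D_0\to\Db(X)$ and $\kappa\colon\Db(X)\to\D_0$, and an integer
$c\ge1$, such that
\begin{itemize}
\item[(1)] $\iota$ preserves stability;
\item[(2)] the map $K(\D_0)\to K(X)$ induced by $\iota$ vanishes on $\Ker Z_0$;
\item[(3)] $\kappa\iota\cong W\otimes\id$, where $W=(\C\oplus\C[-1])^{\oplus c}$.
In particular $\iota$ is faithful.
\end{itemize}
\end{thm}
{\bf Proof. }
After a rational rotation, to be undone at the end, and after shifting the $P_j$,
we may assume that all $P_j$ have phases in $(0,1)$. Choose $z_1,z_2\in\Q(i)$ in
the open upper half-plane with $\arg z_1>\arg Z_0(P_j)>\arg z_2$ for all $j$.
Dividing them by a positive integer, we may assume that the image of $Z_0$ lies in
$\Z z_1+\Z z_2$. Put $z(a,b):=az_1+bz_2$. Then $Z_0(P_j)=z(a_j,b_j)$ with positive
integers $a_j,b_j$.

Let $Q_m$ be the quiver with $m$ arrows from a vertex $1$ to a vertex $2$, where
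$m\ge\max_ja_jb_j$. Choose a representation $M_j$ of dimension vector $(a_j,b_j)$
whose arrows span $\Hom(\C^{a_j},\C^{b_j})$. A proper nonzero subrepresentation has
dimension vector $(0,b)$, or $(a,b_j)$ with $a<a_j$. So $M_j$ is stable for the
central charge $z$.

Let $\E$ be the bounded derived category of finite dimensional modules over
$\C Q_2\otimes\C Q_m$. These modules are the diagrams $M\rightrightarrows M'$ of
representations of $Q_m$. The category $\E$ has a full exceptional collection, and
$K(\E)=\Z^2\oplus\Z^2$. For a small rational $\eta>0$, the central charge
\[
Z_\E(M\rightrightarrows M'):=(\tfrac12+i\eta)\,z(M)+(\tfrac12-i\eta)\,z(M')
\]
maps the four simple modules into the open upper half-plane. So it defines a
rational stability condition with full support.

Let $R_j$ be the representation $\C\rightrightarrows\C$ of $Q_2$ whose arrows are
multiplication by $1$ and by $j$, and put $T_j:=R_j\otimes M_j$. Then
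$Z_\E(T_j)=Z_0(P_j)$. The submodules of $T_j$ are the pairs
$M\subset M'\subset M_j$. At $\eta=0$, every proper nonzero submodule other than
$(0,M_j)$ has smaller phase than $T_j$, and $(0,M_j)$ has smaller phase as soon as
$\eta>0$. Only finitely many dimension vectors occur. So all $T_j$ are stable if
$\eta$ is small enough.

The space $\Hb(R_j,R_k)$ is $\C\oplus\C[-1]$ for $j=k$ and zero otherwise. By the
K\"unneth formula, $\Hb(T_j,T_k)=0$ for $j\ne k$. Let $c$ be a common multiple of
the $a_j$. Let $L_j$ be the tensor product of $R_j$ with $c/a_j$ copies of the
projective representation of $Q_m$ at the vertex $1$. Then $\Hb(L_j,T_k)$ is $W$
for $j=k$ and zero otherwise.

Consider $\D^{(0)}:=\D_0\oplus\E$ with the direct sum of the two stability
conditions. Define $v\colon K(\D^{(0)})\to K(\E)$ to be the identity on $K(\E)$,
and to send $\alpha\in K(\D_0)$ to $(d,d)$, where $d\in\Z^2$ is determined by
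$z(d)=Z_0(\alpha)$. The central charge of $\D^{(0)}$ is $Z_\E\circ v$. The support
property with respect to $v$ holds because $z\colon\R^2\to\C$ is an isomorphism,
and we have $v(P_j)=v(T_j)$. The functor
\[
\kappa^{(0)}\colon\D^{(0)}\to\D_0,\qquad
(D,E)\mapsto(W\otimes D)\oplus\bigoplus_{j}\RHom(L_j,E)\otimes P_j
\]
sends both $P_j$ and $T_j$ to $W\otimes P_j$.

For $j=1,\dots,n$ in turn, let $\D^{(j)}$ be obtained from $\D^{(j-1)}$ by
identifying the images of $P_j$ and $T_j$. We have
$\Hb(P_k\oplus T_k,P_j\oplus T_j)=0$ for $k>j$. So by Lemma \ref{lem:formal} (2),
the $j$-th step does not change the morphisms among the $P_k,T_k$ with $k>j$, and
\eqref{eq:assumption} holds at every step. Theorem \ref{thm:identify} carries the
stability condition along, keeping the remaining $P_k,T_k$ stable. Lemma
\ref{lem:formal} (3) carries $\kappa^{(0)}$ along.

The $[P_j]$ form a basis of $K(\D_0)$, so $v$ induces an isomorphism
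$K(\D^{(n)})\cong K(\E)$. Hence the stability condition on the complemented
category $\D^{(n)}$ has full support, and $\Ker Z_0$ maps to zero in
$K(\D^{(n)})$. We conclude by Proposition \ref{prop:embedding}.
\endproof

\section{Applications}
\subsection{A stability condition on an abelian threefold}
Let $C$ be an elliptic curve with origin $o$. Put $A=C^3$, and let $H$ be the
divisor class of $\cO_C(o)^{\boxtimes3}$. For $E\in\Db(A)$ write
$v_k(E)=H^{3-k}\ch_k(E)$.

Let $\B$ be the tilt of $\mathrm{Coh}(A)$ at $H$-slope zero. For $\alpha>0$,
tilt-stability on $\B$ is defined by the slope
$\nu_\alpha=(v_2-\frac{\alpha^2}2v_0)/v_1$, which is $+\infty$ if $v_1=0$. An
object $E$ is $\nu_\alpha$-stable if $\nu_\alpha(D)<\nu_\alpha(E/D)$ for all
$0\ne D\subsetneq E$. Put $\nu:=\nu_{\sqrt3}$. Let $\H_A$ be the tilt of $\B$
generated by the $\nu$-semistable objects with $\nu>0$ and the shifts by $[1]$ of
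those with $\nu\le0$. We use the following results.
\begin{itemize}
\item[(a)] The $\nu_\alpha$-stability of an object is an open condition in $\alpha$
\cite[Remark 2.5]{BMS}.
\item[(b)] Every $\nu_\alpha$-semistable object satisfies
$\alpha^2(v_1^2-2v_0v_2)+4v_2^2-6v_1v_3\ge0$ \cite[Theorems 1.1 and 4.2]{BMS}.
\item[(c)] The heart $\H_A$ with the central charge
$-v_3+\frac92v_1+3i(v_2-\frac32v_0)$ is a stability condition. Its torsion objects
are extensions of zero-dimensional sheaves by objects $E[1]$, where $E$ is
$\nu$-semistable with $\nu(E)=0$. This is the construction of \cite{BMT} for the
polarization $3H$ and zero B-field, together with \cite[Theorem 1.1]{BMS}.
\end{itemize}

\begin{lem}
\label{lem:abelian}
The heart $\H_A$ and the central charge
\[
Z_A:=-v_3+\tfrac12v_1+i\,(v_2-\tfrac32v_0)
\]
define a rational stability condition $\sigma_A$. If $\Psi$ is a composition of
Fourier transforms and tensor products with line bundles, then $\Psi(\cO_x)$ is
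$\sigma_A$-stable for every $x\in A$. In particular, line bundles are stable.
\end{lem}
{\bf Proof. }
By (c) and Lemma \ref{lem:rational}, $\H_A$ is noetherian and its torsion objects
have finite length. So it suffices to show that $Z_A<0$ on simple torsion objects.
This is clear for zero-dimensional sheaves. Let $E[1]$ be simple, with $E$ as in
(c). For $0\neq D\subsetneq E$ in $\B$, the object $D[1]$ lies in $\H_A$, and the
nonzero morphism $D[1]\to E[1]$ is an epimorphism there. Its kernel $E/D$ lies in
$\H_A\cap\B$, so $\nu(E/D)>0\ge\nu(D)$. Thus $E$ is $\nu$-stable. Substituting
$v_2=\frac32v_0$ in (b) and using (a), we get
\[
(\alpha^2-3)(v_1^2-3v_0^2)+6v_1\,(\tfrac12v_1-v_3)\ge0
\]
for all $\alpha$ near $\sqrt3$. Here $v_0$ and $v_1$ are integers and $v_1>0$, so
$v_1^2-3v_0^2\ne0$. Choosing $\alpha$ on the appropriate side of $\sqrt3$, we
obtain $Z_A(E)=\frac12v_1-v_3>0$, as required.

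For the second assertion we follow the argument of \cite{FLZ}. By construction,
$\sigma_A$ is invariant under the group generated by translations and $\Pic^0(A)$.
This group is normalized by $\Psi$ \cite{Mu}. So $\Psi^{-1}\sigma_A$ is invariant
under $\Pic^0(A)$, which therefore permutes the isomorphism classes of stable
factors of $\cO_x$ for this stability condition. Being divisible, $\Pic^0(A)$ fixes
each of them.

A coherent sheaf fixed by $\Pic^0(A)$ has finite support. Otherwise we could pull
it back to the normalization of a curve in its support, divide by torsion and take
determinants, and all of $\Pic^0(A)$ would become trivial on that curve, which is
impossible. So each stable factor has finite support, scalar endomorphisms and no
negative self-extensions. By \cite[Lemma 4.5]{Hu} it is a shifted skyscraper sheaf.
One of the factors is supported at $x$, so $\cO_x$ is stable for
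$\Psi^{-1}\sigma_A$.
\endproof

Let $\Gamma=\{\pm1\}^3$ act on $A$ factorwise, and let $\D_1=\Db_\Gamma(A)$ be the
equivariant derived category. Put $\lam:=2+\sqrt3$.

\begin{prop}
\label{prop:threefold}
The category $\D_1$ has a rational stability condition $\sigma_1$, a full
exceptional collection of $\sigma_1$-stable objects, a split-generator $G_1$ and an
endofunctor $g$ such that, for each $t$ and $n\to\infty$,
\[
m_{\sigma_1,t}(g^nG_1)\asymp\lam^n,\qquad p_t(G_1,g^nG_1)\asymp\lam^{3n}.
\]
\end{prop}
{\bf Proof. }
The stability condition $\sigma_A$ is $\Gamma$-invariant. By \cite{MMS} it induces
a stability condition $\sigma_1$ whose central charges, semistability and phases are
those of the underlying objects. The stack $[C/\pm1]$ is a weighted projective
line, so it has a full exceptional collection of line bundles \cite{GL}. Exterior
products give such a collection in $\D_1$. Its members are stable, since the
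underlying line bundles are stable.

Let $g_C$ be the functor on $\Db(C)$ with kernel
$\cO(\Delta_C+o\times C+C\times o)$, where $\Delta_C$ is the diagonal. It is the
Fourier transform composed on both sides with $\otimes\,\cO_C(2o)$. It sends a
stable bundle of rank $a$ and degree $d\ge0$ to a stable bundle of rank $2a+d$ and
degree $3a+2d$. In other words, it multiplies $d+a\sqrt3$ by the unit $\lam$. The
kernel of $g_C^{\boxtimes3}$ is given by a divisor which is invariant under the
diagonal action of $\Gamma$. So $g_C^{\boxtimes3}$ lifts to an endofunctor $g$ of
$\D_1$.

The bundle $G_A=\bigoplus_{k=0}^3\cO(3kH)$ is a split-generator of $\Db(A)$
\cite[Theorem 4]{Or1}. The induced equivariant object $G_1$ is a split-generator of
$\D_1$, with underlying object $G_A^{\oplus8}$. Put $V_{k,n}:=g_C^n\cO_C(3k\,o)$.
The object underlying $g^nG_1$ is a sum of eight copies of
$\bigoplus_kV_{k,n}^{\boxtimes3}$. The rank $a$ and degree $d$ of $V_{k,n}$ satisfy
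$d+a\sqrt3=\lam^n(3k+\sqrt3)$. Hence $d^2-3a^2=9k^2-3$, $a\asymp\lam^n$ and
$d/a\to\sqrt3$.

For $V_{k,n}^{\boxtimes3}$ we have $(v_0,v_1,v_2,v_3)=(6a^3,6a^2d,3ad^2,d^3)$, and
therefore
\[
Z_A(V_{k,n}^{\boxtimes3})=(d^2-3a^2)(-d+3ia)=(9k^2-3)(-d+3ia).
\]
This bundle is stable by Lemma \ref{lem:abelian}. Its phase lies in $(-2,1]$,
because $\H_A$ is a double tilt of $\mathrm{Coh}(A)$. This proves the first
estimate. For large $n$, the space $\Hb(V_{l,0},V_{k,n})$ has dimension
$|d-3la|\asymp\lam^n$ and lies in degree $0$ or $1$. The second estimate follows
from adjunction and the K\"unneth formula.
\endproof

\subsection{A stability condition on Nagata's surface}
Let $Y$ be the blow-up of $\bP^2$ at $16$ very general points. Let $l$ be the
preimage of a general line, let $e_1,\dots,e_{16}$ be the exceptional curves, and
put
\[
\omega:=4l-e_1-\dots-e_{16}.
\]
Then $\omega^2=0$ and $K_Y\cdot\omega=4$. Nagata \cite{Na} proved that a plane curve
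of degree $d$ with multiplicity at least $m$ at all $16$ points satisfies $d>4m$.
Since the points are very general, the existence of a curve with given
multiplicities is invariant under permuting them. Taking the union over the cyclic
permutations, we find that $\omega$ has positive degree on every curve in $Y$.

Since $\omega$ is nef, torsion-free sheaves have Harder-Narasimhan filtrations for
the slope $\mu=\omega\ch_1/\ch_0$, and $\mu$-semistable ones satisfy the Bogomolov
inequality $\ch_1^2\ge2\ch_0\ch_2$ (see \cite{GKP} or \cite[Theorem 7.3.3]{HL}). Let
$\T$ consist of the sheaves whose quotient by the torsion subsheaf has only
positive slopes. Let $\F$ consist of the torsion-free sheaves with only
non-positive slopes. As in \cite{Br2,AB}, put
\[
\H_Y:=\F[1]*\T,\qquad Z_a:=-\ch_2+a\ch_0+i\,\omega\ch_1 .
\]

\begin{prop}
\label{prop:surface}
For every integer $a\ge1$, the pair $(Z_a,\H_Y)$ is a rational stability condition
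on $\Db(Y)$. The skyscraper sheaves $\cO_y$ are stable of phase $1$. The objects
$\cO(n\omega)[1]$ are semistable of phase $1$ and mass $a$. For large $a$, there is
a full exceptional collection of stable objects.
\end{prop}
{\bf Proof. }
We have $\Im Z_a\ge0$ on $\H_Y$. Suppose that $\Im Z_a(B)=0$ for $B\in\H_Y$. Then
the sheaf $H^0(B)$ is zero-dimensional, because $\omega$ is positive on curves. The
sheaf $H^{-1}(B)$ is zero or $\mu$-semistable of slope zero. For it, the Hodge
index theorem gives $\ch_1^2\le0$, and hence $\ch_2\le0$. So $Z_a(B)<0$ if $B\ne0$.

To see that $\H_Y$ is noetherian, it suffices, as in Lemma \ref{lem:stability}, to
treat chains $B_1\subset B_2\subset\dots\subset E$ with $\Im Z_a(B_n)=0$. For large
$n$, the sheaf $R=H^{-1}(E)/H^{-1}(B_n)$ does not depend on $n$. We have exact
sequences
\[
0\to R\to H^{-1}(E/B_n)\to H^0(B_n)\to H^0(E).
\]
The sheaf $H^{-1}(E/B_n)$ is torsion-free and agrees with $R$ outside a finite set,
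so it embeds in $R^{\vee\vee}$. Hence the length of $H^0(B_n)$ is bounded. Then
$|Z_a(B_n)|$ is bounded, and the chain stabilizes. So Lemma \ref{lem:rational}
applies.

A subobject of $\cO_y$ in $\H_Y$ is a zero-dimensional sheaf whose map to $\cO_y$
has kernel in $\F$. So $\cO_y$ is simple. The object $\cO(n\omega)[1]$ lies in
$\H_Y$ and has central charge $-a$.

The line bundles $\cO(l),\cO(l+e_1),\dots,\cO(l+e_{16}),\cO(2l),\cO(3l)$ form a full
exceptional collection. Let $L$ be one of them, and put $d:=\omega\cdot L\ge4$. A
nonzero subobject $B\subsetneq L$ in $\H_Y$ is a sheaf in $\T$ of positive rank, so
$1\le\Im Z_a(B)\le d$. In particular, the largest phase of $L$ for $Z_1$ is less
than $1$. So there is a constant $b$ with $\Re Z_1(B)\ge-b$ for all such $B$. If
$\Im Z_a(B)=d$, then $L/B$ has phase $1$, and $B$ has smaller phase than $L$.
Otherwise
\[
\frac{\Re Z_a(B)}{\Im Z_a(B)}\ge\frac{a-1-b}{d-1}>\frac{a-\ch_2(L)}{d}
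=\frac{\Re Z_a(L)}{\Im Z_a(L)}
\]
once $a$ is large, independently of $B$. Hence $L$ is stable.
\endproof

\subsection{Mass growth and boundedness}
\label{sec:main}
Fix a large $a$. Put $\D_0:=\D_1\oplus\Db(Y)$, with the direct sum $\sigma_0$ of
the stability conditions in Propositions \ref{prop:threefold} and
\ref{prop:surface}. It satisfies the assumptions of Theorem \ref{thm:realization}.
Let $(X,\sigma,\iota,\kappa,c)$ be any data satisfying the conclusions of that
theorem, and let $\Sigma\subset\Stab(X)$ be the connected component of $\sigma$.
Extend $g$ by the identity on $\Db(Y)$, and put
\[
F:=\iota\circ g\circ\kappa\colon\Db(X)\to\Db(X).
\]

\begin{thm}
\label{thm:gap}
Put $w:=c(1+e^{-t})$. For all $\tau\in\Sigma$ and $t\in\R$ we have
\[
h_{\tau,t}(F)=\log w+\log\lam,\qquad h_t(F)=\log w+3\log\lam .
\]
\end{thm}
{\bf Proof. }
By Proposition \ref{prop:Ikeda} (3) we may take $\tau=\sigma$. Let $G_0$ be the sum
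of $G_1$ and a split-generator of $\Db(Y)$. The estimates of Proposition
\ref{prop:threefold} hold for $G_0$ as well. Choose a split-generator $G$ of
$\Db(X)$ which has $\iota G_0$ as a direct summand. Theorem \ref{thm:realization}
(3) gives
\[
F^n\iota G_0\cong W^{\otimes n}\otimes\iota g^nG_0 .
\]
Since $FG$ lies in the image of $\iota$, the number $b:=\delta_t(\iota G_0,FG)$ is
finite, and $\delta_t(F^{n-1}\iota G_0,F^nG)\le b$ for all $n\ge1$.

As $\iota$ preserves masses, $m_{\sigma,t}(F^n\iota G_0)\asymp w^n\lam^n$. By
Proposition \ref{prop:Ikeda} (1),
\[
m_{\sigma,t}(F^n\iota G_0)\le m_{\sigma,t}(F^nG)\le
b\,m_{\sigma,t}(F^{n-1}\iota G_0).
\]
So Proposition \ref{prop:Ikeda} (2) gives the first formula. As $\iota$ is
faithful,
\[
p_t(G,F^nG)\ge p_t(\iota G_0,F^n\iota G_0)\ge w^n\,p_t(G_0,g^nG_0).
\]
In the other direction, $\delta_t(G,\iota G_0)\le1$ gives
\[
\delta_t(G,F^nG)\le b\,\delta_t(\iota G_0,F^{n-1}\iota G_0)
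\le b\,w^{n-1}\delta_t(G_0,g^{n-1}G_0).
\]
Applying Proposition \ref{prop:DHKK} to $\Db(X)$ and to $\D_0$, we obtain
$\delta_t(G,F^nG)\asymp w^n\lam^{3n}$.
\endproof

\begin{thm}
\label{thm:unbounded}
For every $\tau\in\Sigma$ there are $\tau$-stable objects $E_n$, all of the same
class in $K(X)$ and of the same phase, such that
$\dim\Hom(\iota\cO_Y,E_n)\to\infty$.
\end{thm}
{\bf Proof. }
The objects $D_n:=\iota\cO(n\omega)[1]$ are $\sigma$-semistable of phase $1$ and
mass $a$. By Riemann-Roch, $\chi(\cO(n\omega))=1-2n$. Since $\iota$ is faithful,
\[
\dim\Hom(\iota\cO_Y,D_n)\ge h^1(Y,\cO(n\omega))\ge2n-1 .
\]
By Proposition \ref{prop:Ikeda} (3), the masses $m_\tau(D_n)$ are bounded. By the
support property, the number of $\tau$-stable factors of $D_n$ is then bounded, and
their classes lie in a finite subset of $K(X)$. The slicings of $\sigma$ and $\tau$
are at finite distance, so the phases of these factors also lie in a finite set.
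Let $E_n$ be a stable factor of $D_n$ for which $\dim\Hom(\iota\cO_Y,E_n)$ is
largest, and pass to a subsequence.
\endproof

\begin{rem}
The kernel of $\iota|_{\Db(Y)}$ is a family over $Y$ of the $\sigma$-stable objects
$\iota\cO_y$. Applying $\kappa$ shows that they are pairwise non-isomorphic. The nef
divisor of Bayer-Macr\`i \cite{BM2} on this family has degree
$\Im(-Z(\iota\cO_B)/Z(\iota\cO_y))=\omega\cdot B$ on a curve $B\subset Y$. So it
equals $\omega$, which is neither big nor semiample.
\end{rem}

\subsection{Non-projective moduli}
The classes $[\iota\cO_l]$ and $4[\iota\cO_{e_j}]$ agree in $K(X)\otimes\Q$ up to a
multiple of $[\iota\cO_y]$. We turn this relation into a relation between curves
of semistable objects.

\begin{thm}
\label{thm:nonproj}
The data $(X,\sigma,\iota,\kappa,c)$ of Section \ref{sec:main} can be chosen with
the following property. There are a smooth projective scheme $M$ and an object of
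$\Db(X\times M)$ whose fibers are $\sigma$-semistable of phase $1$ and of a fixed
class, such that no morphism $M\to\bP^s$ has the S-equivalence classes as its
nonempty fibers.
\end{thm}
{\bf Proof. }
Start with any data as in Section \ref{sec:main}. Call the variety $X_0$, the
stability condition $(Z,\sli)$ and its heart $\H$. A {\it family} over a smooth
projective variety $B$ will mean an object of $\Db(X_0\times B)$ whose derived
fibers at closed points lie in $\H$. We write $p$ for the projection to $X_0$.

{\it Step 1: families with the same class.}
Let $\cQ$ be the class of families $\N$ over $\bP^1$ with $Rp_*\N(n)\in\H$ for
$n\gg0$. Let $K(\cQ)$ be the group generated by their isomorphism classes, modulo
the relations given by triangles with all three terms in $\cQ$. Exterior products
of objects of $\H$ with vector bundles give a map
$K(X_0)\otimes K(\bP^1)\to K(\cQ)$.

Let $\cK\in\Db(X_0\times Y)$ be the kernel of $\iota|_{\Db(Y)}$. Let
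$\gamma\colon\bP^1\to R$ be a map of degree $d\ge1$ onto a smooth rational curve
$R\subset Y$. Then $\gamma^*\cK\in\cQ$, because
$Rp_*(\gamma^*\cK(n))=\iota\gamma_*\cO(n)$. The resolution of the diagonal of $R$
gives a triangle
\[
\iota\cO_R(-1)\boxtimes\cO(-d)\to\iota\cO_R\boxtimes\cO\to\gamma^*\cK .
\]
So the class of $\gamma^*\cK(k)$ is the image of
\[
[\iota\cO_y]\otimes[\cO]+\bigl(d\,[\iota\cO_R(-1)]+k\,[\iota\cO_y]\bigr)
\otimes[\mathrm{pt}].
\]
Choose $\gamma_0\colon\bP^1\to l$ of degree $2$, and $\gamma_j\colon\bP^1\to e_j$ of
degree $8$ for $1\le j\le16$. Put $\F_0:=\gamma_0^*\cK$ and
$\F_j:=\gamma_j^*\cK(1)$. In all cases the coefficient of $[\mathrm{pt}]$ has
central charge $3+8i$. By Theorem \ref{thm:realization} (2), we get
$[\F_0]=[\F_j]$ in $K(\cQ)$.

We now use Heller's criterion \cite{He}. Writing out the relation $[\F_0]=[\F_j]$,
we find triangles $A_1\to A_2\to A_3$ and $A'_1\to A'_2\to A'_3$ in $\cQ$ with
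\[
\B_j:=\F_0\oplus A_1\oplus A_3\oplus A'_2\cong\F_j\oplus A'_1\oplus A'_3\oplus A_2 .
\]
Then $\F_0\oplus\B_j$ and $\F_j\oplus\B_j$ both lie in
$(\F_0\oplus\F_j\oplus A_1\oplus A'_1)*(A_3\oplus A'_3)$. Let $\B$ be the direct sum
of all $\B_j$ and of a constant family with $r>0$. We obtain
$\N'_j,\N''_j\in\cQ$ such that
\begin{equation}
\label{eq:heller}
\F_0\oplus\B,\ \F_j\oplus\B\ \in\ \N'_j*\N''_j\qquad(1\le j\le16).
\end{equation}

{\it Step 2: framed families.}
A {\it framing} of a family $\N$ by $G\in\H$ is a morphism $G\boxtimes\cO\to\N$
which is an epimorphism in $\H$ on each fiber. Call $\N$ {\it generated} if
$Rp_*\N\in\H$ and the evaluation map is a framing. An extension of generated
families is generated. For $\N\in\cQ$, the triangles
$Rp_*\N(n-1)\to Rp_*\N(n)\to\N_b$ show that $\N(n)$ is generated for $n\gg0$. So
after a common twist we may assume that all of $\F_j,\B,\N'_j,\N''_j$ are
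generated.

Multiply each extension class in \eqref{eq:heller} by a nonzero section of
$\cO(1)$ on a second copy of $\bP^1$. This gives $32$ generated families over
$\bP^1\times\bP^1$, lying in $(\N'_j\boxtimes\cO(1))*(\N''_j\boxtimes\cO)$. Each
restricts to $\N_j:=\N'_j\oplus\N''_j$ on one slice $\bP^1\times\{\mathrm{pt}\}$,
and to $\F_0\oplus\B$ or $\F_j\oplus\B$ on the others.

Let $G$ be the direct sum of the direct images under $p$ of these $32$ families, of
the $\N_j$, of $\F_0,\dots,\F_{16}$ and of $\B$. Frame each of these families
through its own summand of $G$, and give $\F_j\oplus\B$ the direct sum of the
framings. Suppose that a family $\N$ over $\bP^1$ has two framings $q_1,q_2$ which
factor through complementary summands of $G$. Then $s_1q_1+s_2q_2$, for a basis
$s_1,s_2$ of $H^0(\cO(1))$, is a framing of $\N\boxtimes\cO(1)$ over
$\bP^1\times\bP^1$ which joins them.

Therefore the framed family $\F_0\oplus\B$ is joined to each $\F_j\oplus\B$ by a
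finite chain of framed families over $\bP^1\times\bP^1$, in which consecutive
members agree on a slice. All fibers of these families have the same class
$\beta\in K(X_0)$, and $r(\beta)>0$.

{\it Step 3: a stability condition for framed objects.}
Consider $G$, the fibers of all the framed families above, and the kernels of the
framings on these fibers. They have bounded mass, by Propositions \ref{prop:DHKK}
and \ref{prop:Ikeda} (1) and semicontinuity. As $Z$ is discrete, the phases of their
Harder-Narasimhan factors form a finite subset of $(0,1]$. Choose $\eps\in(0,1/2)$
below this set with $\cot\pi\eps\in\Q$. The heart $\H_\eps:=\sli((\eps,1+\eps])$ is
noetherian, and the framings are fiberwise epimorphisms in $\H_\eps$.

Let $\D^+:=\Db(X_0)\{G[1]\}=\langle U,\Db(X_0)\rangle$. We have
$\Hom^{\le0}(U,\H_\eps)=0$. So by \cite[Lemma 2.1]{CP}, $\H_\eps$ and $U$ generate
a heart in $\D^+$. It is the category of triples $(V,E,q)$, where $V$ is a finite
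dimensional vector space, $E\in\H_\eps$ and $q\colon V\otimes G\to E$ (for similar
categories, see \cite{EH}). This category is noetherian. Put
\[
Z(U):=-r(\beta)(\cot\pi\eps+i),
\]
which has phase $1+\eps$. By Lemma \ref{lem:rational} and a rational rotation, we
get a rational stability condition on $\D^+$ in which the triples have phases in
$(\eps,1+\eps]$. The inclusion of $\Db(X_0)$ preserves stability, since $\H_\eps$
is closed under subobjects in the category of triples.

We check that it has full support. Let $(V,E,q)$ be semistable of phase $\phi$, and
let $\psi>\eps$ be the smallest phase of $G$. The phases of the subobject $E$ are
at most $\phi$. If $\phi<\psi$, then $q=0$, so $V=0$ and $E$ is semistable on
$X_0$. Suppose that $\phi\ge\psi$. The image of $q$ is a quotient of $V\otimes G$,
and $\Cok q$ is a quotient of the triple. So the phases of $E$ are at least $\psi$.
Thus $U$ and all Harder-Narasimhan factors of $E$ have phases in the interval
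$[\psi,1+\eps]$, whose length is less than $1$. Hence $m_\sigma(E)+\dim V$ is at
most a constant times $|Z(V,E,q)|$, and full support follows from that on $X_0$.

Apply Proposition \ref{prop:embedding} to $\D^+$, and let $X$ and $\sigma$ now
denote the result. Composing $\iota$ with the embedding $\Db(X_0)\to\Db(X)$, and
$\kappa$ with a left inverse of it, we get new data as in Section \ref{sec:main}.

{\it Step 4: the obstruction.}
A framed family $\N$ over $B$ gives an object of $\Db(X\times B)$, namely the cone
of $U[-1]\boxtimes\cO\to G\boxtimes\cO\to\N$. Its fibers are the triples
$(\C,\N_b,q_b)$. For $\B$ and for the families in the chains, these triples have
phase $1$, because $r(\N_b)=r(\beta)$. As $q_b$ is an epimorphism, a proper
subobject of such a triple is a subobject of $\N_b$, and so has phase at most $1$.
Hence the triples are semistable.

Let $M$ be the disjoint union of the bases of all families in the chains and of
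$Y\times\bP^1$. On the last component we take the objects
$\iota\cO_y\oplus(\C,\B_b,q_b)$. All objects parametrized by $M$ are semistable of
phase $1$ and class $\beta+[U]$. Suppose that the nonempty fibers of
$f\colon M\to\bP^s$ are the S-equivalence classes. On $Y\times\bP^1$ write
$f^*\cO(1)=L\boxtimes\cO(k)$. The $\iota\cO_y$ are stable and pairwise
non-isomorphic, so $f$ is injective on $Y\times\{b\}$. Hence $L$ is ample.

The degree of $f^*\cO(1)$ on the slices $\bP^1\times\{\mathrm{pt}\}$ is constant
along each chain. The fiber at $b$ of the framed family $\F_j\oplus\B$ has the
subobject $\iota\cO_{\gamma_j(b)}$ with quotient $(\C,\B_b,q_b)$. So on the
corresponding slice, $f$ coincides with $f|_{Y\times\bP^1}\circ(\gamma_j,\id)$. It
follows that $2\,L\cdot l+k=8\,L\cdot e_j+k$ for $1\le j\le16$. Therefore
\[
L\cdot\omega=4\,L\cdot l-\sum_{j=1}^{16}L\cdot e_j=0 .
\]
Since $L$ is ample, $\omega^2=0$ and $\omega$ is not numerically trivial, this
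contradicts the Hodge index theorem.
\endproof

Theorems \ref{thm:gap} and \ref{thm:unbounded} apply to the data of Theorem
\ref{thm:nonproj}. This proves Theorems \ref{thm:intro1} and \ref{thm:intro2}.

\end{document}
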